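\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\I}{\mathrm i}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}

\title{WKB approximation of quantum Stokes matrices,\\ shift of argument subalgebras and canonical basis}
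\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Xu obtained $\gl_n$-crystals from the WKB approximation of quantum Stokes matrices at a caterpillar point, and conjectured the same at every real regular irregular term $u$. We prove this conjecture, for $\gl_n$ and for all simple Lie algebras. We also prove his conjecture that the canonical basis defined by the Stokes matrices converges to the eigenbasis of the shift of argument subalgebra. The error is $O(h^{-1})$ uniformly on the whole Weyl chamber, and this rate is optimal. The WKB ansatz behind the first conjecture turns out to be false, already for $\gl_3$. On the dual canonical basis, however, the crystal formula holds for every vector, with no genericity condition.
\end{abstract}

\section{Introduction and main results}

The Stokes matrices of the quantum confluent hypergeometric equation generate a representation of $U_q(\gl_n)$ with $q=e^{h/2}$ \cite{X2}. The WKB limit $h\to+\infty$ of the equation should therefore be described by crystals. Xu \cite[Theorem 1.22]{X1} proved this for generic Gelfand-Tsetlin vectors, after sending the irregular term $u$ to a caterpillar point $u_{\rm cat}$, where the Stokes matrices have a closed formula. Further results at that point are in \cite{X3}. For regular $u$ he formulated two conjectures \cite[Conjectures 1.18 and 1.24]{X1}. To our knowledge the first has been available only under an unproved WKB ansatz (\cite[Assumption 1]{X2}), and the second only for $n\le3$.

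In this paper we prove both conjectures, in every Lie type and with a uniform and optimal error term, and we disprove the ansatz.

\subsection{Quantum Stokes matrices and the eigenbasis}

Let $\g$ be a complex simple Lie algebra or $\gl_n$, with Cartan subalgebra $\h$, roots $\Pi$ and simple roots $\alpha_k$. Normalize the invariant form so that short roots have square length $2$ (for $\gl_n$, take the trace form). For $h>0$ put
\[q=e^{h/2},\qquad d_k=(\alpha_k,\alpha_k)/2,\qquad q_k=q^{d_k}.\]
Choose root vectors with $(x_\alpha,x_{-\alpha})=1$. Finite dimensional modules carry Hermitian products for which $\h(\R)$ is self-adjoint and $x_\alpha^*=x_{-\alpha}$. Let $\Omega\in\g\otimes\g$ be the Casimir tensor. We fix $V=L(\lambda)$, with $\lambda$ dominant integral, and the chamber
\[\U=\{u\in\h(\R)\mid \alpha_k(u)<0\text{ for all }k\}.\]
Every real regular $u$ lies in $\U$ for a suitable choice of simple roots. For a second module $W$, consider the equation on $V\otimes W$
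\begin{equation}\label{eq}
\frac{dF}{dz}=-h\Big(\I u^{(2)}+\frac1{2\pi\I}\frac{\Omega}{z}\Big)F,\qquad u^{(2)}=1\otimes u,\quad \I=\sqrt{-1}.
\end{equation}
Its Stokes matrices $S_\pm(u)$ are recalled in Section \ref{s:can}. For each $k$, choose an irreducible $W=W_k$ with an extremal weight $\nu_k$ such that $\nu_k(\alpha_k^\vee)=1$, and unit vectors $w_k,w_k'$ of weights $\nu_k,\nu_k-\alpha_k$. The \emph{subdiagonal entries} are the partial matrix coefficients
\[s_k^+(u)=\langle w_k'|S_+(u)|w_k\rangle,\qquad s_k^-(u)=\langle w_k|S_-(u)|w_k'\rangle=s_k^+(u)^*\quad\in{\rm End}(V).\]
For $\gl_n$ take $W_k=(\C^n)^*$, with $w_k',w_k$ the $k$-th and $(k+1)$-th basis vectors. Then $\U=\{u_1<\dots<u_n\}$, equation \eqref{eq} is the equation $F'=h(\I u+\frac{T}{2\pi\I z})F$ of \cite{X1}, and $s_k^+$, $s_k^-$ are its Stokes entries $S_{h+}(u)_{k,k+1}$, $S_{h-}(u)_{k+1,k}$.

For $u\in\U$, the shift of argument subalgebra $\A(u)\subset U(\g)$ has simple spectrum on $V$ \cite{FFRy}. Let $\{\xi_b(u)\}_{b\in B}$ be an orthonormal eigenbasis, smooth in $u$. Halacheva, Kamnitzer, Rybnikov and Weekes \cite{HKRW} defined a crystal structure $(\wt,\te_k,\tf_k,\ve_k,\vp_k)$ on $B$, recalled in Section \ref{s:shift}, and identified it with Kashiwara's crystal $B(\lambda)$. A vector indexed by $\te_kb=0$ or $\tf_kb=0$ is understood to be zero. Put
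\[c_k(b)=(\wt b,\nu_k)+d_k\,\ve_k(b).\]
For $\gl_n$ this is $\ve_k(b)-\wt_{k+1}(b)$. For vectors depending on $h$ and $u$, we write
\[v\approx v'\quad\text{if}\quad \min_{\theta\in\R}\|v-e^{\I\theta}v'\|\le C/h\ \text{ for all }h\ge1,\]
where \emph{$C$ depends only on $\g$ and $\lambda$}. In particular $C$ does not depend on $u$.

\subsection{The WKB approximation at an arbitrary point}

Our first result is an exact normal form for the subdiagonal entries.

\begin{thm}\label{A}
For every $k$, $u\in\U$ and $h>0$, there is an orthonormal basis $\{\eta_b\}_{b\in B}$ of $V$, with $\eta_b$ of weight $\wt b$, such that $\eta_b\approx\xi_b(u)$ and
\begin{equation}\label{normal}
s_k^+(u)\,\eta_b=e^{\I\theta_b}\,q^{c_k(b)}\sqrt{\big(1-q_k^{-2\ve_k(b)}\big)\big(1-q_k^{-2\vp_k(b)-2}\big)}\ \eta_{\te_kb}
\end{equation}
for some real numbers $\theta_b$.
\end{thm}

Thus the partial isometries in the polar decompositions of $s_k^\pm(u)$ are the crystal operators, up to phases and a uniform $O(h^{-1})$. Conjecture 1.18 of \cite{X1} concerns $s_k^\pm(u)\xi_b(u)$ itself. This is more delicate, because the singular values in \eqref{normal} have different exponential sizes. The conjecture starts from the ansatz
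\begin{equation}\label{ansatz}
s_k^+(u)\,\xi_b(u)=\sum_{a}e^{h\phi_{ba}(u)+\I g_{ba}(u,h)}\big(\xi_a(u)+O(h^{-1})\big),\qquad \phi_{ba},\,g_{ba}\text{ real}.
\end{equation}
A vector is called generic if it has such an expansion with a single largest exponent. The conjecture asserts that the leading terms on generic vectors are given by the operators of a crystal structure on the eigenbasis. Any expansion \eqref{ansatz} implies condition (a) below, so the next theorem proves the conjecture.

\begin{thm}\label{B}
For every $k$, $u\in\U$ and $b\in B$, the following are equivalent:
\begin{itemize}
\item[(a)] for some $c\in\R$, the function $e^{-ch}\|s_k^+(u)\xi_b(u)\|$ has a finite nonzero limit as $h\to+\infty$;
\item[(b)] $\te_kb\ne0$, and $s_k^+(u)^{\ve_k(b)+1}\xi_b(u)=0$ for all $h>0$;
\item[(c)] $\te_kb\ne0$, and $q^{-c_k(b)}s_k^+(u)\,\xi_b(u)\approx\xi_{\te_kb}(u)$.
\end{itemize}
The same holds with $s_k^-,\tf_k,\vp_k$ in place of $s_k^+,\te_k,\ve_k$, and with the same exponent $c_k(b)$.
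\end{thm}

By \eqref{normal}, the vanishing in (b) is automatic if $\ve_k(b)$ is maximal among the elements of weight $\wt b$.

\subsection{The canonical basis and the removal of genericity}

After rescaling on weight spaces, the $s_k^\pm(u)$ make $V$ the irreducible $U_q(\g)$-module of highest weight $\lambda$ (Proposition \ref{qgroup}). Let $\{G_b\}_{b\in B}$ be its canonical basis and $\{G_b^*\}$ the dual basis for the Hermitian product. Both depend on $u$ and $h$. Put $\zeta_b=G_b^*/\|G_b^*\|$.

\begin{thm}\label{C}
For all $u\in\U$ and $b\in B$ we have $G_b/\|G_b\|\approx\xi_b(u)$ and $\zeta_b\approx\xi_b(u)$. Moreover, for all $k$,
\[q^{-c_k(b)}s_k^+(u)\,\zeta_b\approx\xi_{\te_kb}(u),\qquad q^{-c_k(b)}s_k^-(u)\,\zeta_b\approx\xi_{\tf_kb}(u).\]
\end{thm}

The first assertion proves Conjecture 1.24 of \cite{X1}; see Remark \ref{convention} for the conventions. The second says that one $O(h^{-1})$ correction of the eigenbasis makes the crystal formula valid for all vectors and all $k$ at once.

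\subsection{Failure of the ansatz and optimality}

The correction in Theorem \ref{C} cannot be omitted.

\begin{thm}\label{D}
Let $\g=\gl_3$ and $\tau=\frac{u_2-u_1}{u_3-u_1}$. Let $b_0\in B$ maximize $\ve_1$ in its weight, and let $b\ne b_0$ have the same weight. For all but finitely many $\tau\in(0,1)$, there are a constant $\varrho>0$ and a real function $\theta(h)$ such that
\[s_1^+(u)\,\xi_b(u)=\frac{e^{\I\theta(h)}q^{c_1(b_0)}}{h}\Big(\varrho\,\xi_{\te_1b_0}(u)+o(1)\Big),\qquad h\to+\infty.\]
If the weight has multiplicity two, this holds for every $\tau$. Consequently \eqref{ansatz} is false. Furthermore, the rate $O(h^{-1})$ in Theorems \ref{A} and \ref{C} cannot be replaced by $o(h^{-1})$.
\end{thm}

For example, $L(3,1,0)$ has two eigenvectors of weight $(1,2,1)$, with $\ve_1(b_0)=2$ and $\ve_1(b)=1$. Although $\te_1b\neq0$, the line through $s_1^+(u)\xi_b(u)$ converges to the eigenline $\te_1b_0$, for every $u\in\U$. This does not conflict with \cite[Theorem 1.22]{X1}, where the limit $\tau\to0$ is taken first: $\varrho$ tends to zero with $\tau$.

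\subsection{The method and earlier work}

The Stokes matrices are parallel for the Casimir connection, which is unitary for real $h$. Near the wall $\alpha_k=0$, the entry $s_k^+$ reduces to rank one, and $\te_k$ is defined at the same wall. So we need an adiabatic theorem, saying that Casimir transport follows the eigenlines of $\A(u)$. The usual one \cite{Kato} requires a spectral gap. Here there is none: the connection involves only the quadratic elements of $\A(u)$, and their eigenvalues on two eigenlines can agree identically in $u$. The main new step is Proposition \ref{divide}, which shows that the coupling of two eigenlines is divisible by the difference of these eigenvalues, up to the boundary of the De Concini-Procesi space.

A link between asymptotic solutions of the KZ equation and crystals was first found by Varchenko \cite{Va}, for $\mathfrak{sl}_2$. Section \ref{s:stokes} adapts known results to our setting. The Casimir equation and the quantum group structure are due to Toledano Laredo \cite{TL} and to Toledano Laredo and Xu \cite{TX} for formal $h$. For $\gl_n$ and numerical $h$, these results, the Yang-Baxter equation and the degeneration at walls are in \cite{X1,X2,X4}. We include proofs because we need all types at numerical $h$.

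\medskip
Section \ref{s:stokes} expresses $s_k^+$ by Casimir transport from a wall. Section \ref{s:adiabatic} proves the adiabatic theorem. Section \ref{s:proofs} deduces the four theorems above.

\section{Quantum Stokes matrices and the Casimir connection}\label{s:stokes}

In this section $h>0$ is fixed. Sections \ref{s:can} and \ref{s:iso} describe the Stokes matrices and their dependence on $u$. Section \ref{s:wall} computes the subdiagonal entries at a wall, and Section \ref{s:qg} derives the quantum group relations.

\subsection{Canonical solutions}\label{s:can}

Put $\hbar=\I h/2\pi$ and $p=-hu$. Then $q=e^{-\pi\I\hbar}$, the element $p$ is dominant, and \eqref{eq} reads
\begin{equation}\label{eq2}
F'=\big(\I p^{(2)}+\hbar\,\Omega/z\big)F.
\end{equation}
For a Levi subalgebra $\fl\supset\h$, let $\Omega_\fl=\Omega_\h+\sum_{\alpha\in\Pi(\fl)}x_\alpha\otimes x_{-\alpha}$ be its Casimir tensor. For the moment allow the real element $p$ to be singular, with centralizer $\mathfrak m$. Since $\hbar\Omega_{\mathfrak m}$ and $\hbar\Omega$ are skew-Hermitian, the equation is nonresonant at $\infty$ and at $0$. By the standard theory (\cite{Ba}, \cite[Section 2]{X1}), there are unique solutions $F_>$ and $F_<$ on the positive and negative real axes with
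\[F_\gtrless(z)=\big(1+O(z^{-1})\big)\,e^{\I zp^{(2)}}(\pm z)^{\hbar\Omega_{\mathfrak m}},\qquad z\to\pm\infty,\]
and these asymptotics persist along all rays in the upper and lower half planes. Each solution is unitary on its own half axis. The Stokes matrices are defined by
\[F_>=F_<S_+\ \text{ in the lower half plane},\qquad F_<=F_>S_-\ \text{ in the upper half plane}.\]
This is the definition of \cite{X1}, where $F_>=F_{h+}$ and $F_<=F_{h-}e^{h[T]/2}$. We use three standard properties.
\begin{itemize}
\item[(S1)] $S_-=S_+^*$, because $F(z)\mapsto (F(\bar z)^*)^{-1}$ preserves \eqref{eq2}.
\item[(S2)] $S_-S_+$ is conjugate to $q^{2\Omega}$, because it is the clockwise monodromy.
\item[(S3)] $S_+-q^{\Omega_{\mathfrak m}}$ strictly lowers the eigenvalues of $p^{(2)}$, by comparison of the asymptotics on the negative imaginary axis.
\end{itemize}

\subsection{Isomonodromy deformation}\label{s:iso}

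Put
\[K_\alpha=\tfrac12(x_\alpha x_{-\alpha}+x_{-\alpha}x_\alpha),\qquad H=\sum_{\alpha>0}K_\alpha\frac{d\alpha}{\alpha},\qquad H_y(u)=\sum_{\alpha>0}\frac{\alpha(y)}{\alpha(u)}K_\alpha\quad(y\in\h).\]
The Casimir equation $d\Psi=\hbar H\Psi$ is integrable \cite{FMTV,MT}, and has the same form in $u$ and in $p$. Let $\T(u,u')$ be its transport from $u'$ to $u$ inside $\U$. It is unitary and preserves weights.

\begin{pro}\label{iso}
With $\T=\T(u,u')$, we have $S_+(u)=(\T\otimes\T)S_+(u')(\T\otimes\T)^{-1}$. Hence
\begin{equation}\label{siso}
s_k^+(u)=e^{\I\theta}\,\T s_k^+(u')\T^{-1}\quad\text{for some }\theta\in\R.
\end{equation}
Moreover $S_+-q^{\Omega_\h}$ is a sum of terms of weights $(\beta,-\beta)$, with $\beta$ a nonzero sum of simple roots.
\end{pro}

\begin{proof}
The forms in $(z,p)$
\[\mathcal B=\I\,d(zp^{(2)})+\hbar\Omega\frac{dz}z+\hbar H^{V\otimes W},\qquad \mathcal B_0=\I\,d(zp^{(2)})+\hbar\Omega_\h\frac{dz}z+\hbar(H^{(1)}+H^{(2)})\]
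define flat connections \cite{FMTV}, unitary for real $z$. Let
\begin{equation}\label{Y}
Y=1+\frac{Y_1}z,\qquad Y_1=\sum_{\alpha\in\Pi}\frac{\hbar}{\I\alpha(p)}\,x_\alpha\otimes x_{-\alpha}.
\end{equation}
Since $H^{V\otimes W}-H^{(1)}-H^{(2)}=\sum_{\alpha\in\Pi}x_\alpha\otimes x_{-\alpha}\,d\alpha/\alpha$, the leading terms cancel and
\[dY-\mathcal BY+Y\mathcal B_0=O(z^{-2})\,dz+O(z^{-1})\,dp,\]
locally uniformly in $p$. On either half axis take a unitary solution $\Phi$ of $d\Phi=\mathcal B\Phi$, and let $\Phi_0=e^{\I zp^{(2)}}|z|^{\hbar\Omega_\h}(\T\otimes\T)$. By the estimate, $\Phi^{-1}Y\Phi_0$ converges at rate $O(z^{-1})$ to a limit independent of $p$. So both $F_>(\T\otimes\T)$ and $F_<(\T\otimes\T)$ solve $d\Phi=\mathcal B\Phi$, and they differ by a constant matrix. This is the first claim. It implies \eqref{siso}, because $w_k$ and $w_k'$ span weight spaces.

Finally, $S_+$ commutes with the diagonal action of $\h$. By the first claim, whether its component of weight $(\beta,-\beta)$ vanishes does not depend on $p$. By (S3), a nonzero component of $S_+-q^{\Omega_\h}$ therefore has $\beta(p)>0$ for all regular dominant $p$.
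\end{proof}

\subsection{Reduction to rank one at a wall}\label{s:wall}

Fix $k$. Let $\fl$ be the Levi subalgebra with roots $\pm\alpha_k$, and put $e_k=d_k^{-1/2}x_{\alpha_k}$, $f_k=e_k^*$. Choose a real $\chi$ with $\alpha_k(\chi)=0$ and $\alpha_j(\chi)<0$ for $j\neq k$. For $u\in\U$ put $u(t)=\chi+t(u-\chi)$. Let $\T_0$ be a limit point of the unitary operators $\T(u,u(t))$ as $t\to0+$.

\begin{pro}\label{wall}
Let $\{v_b\}$ be an orthonormal basis of $V$ which is a union of weight bases of irreducible $\fl$-submodules. Define $\te_kb$ by $\C e_kv_b=\C v_{\te_kb}$, and let $\ve_k(b),\vp_k(b)$ be the largest exponents for which $e_k^{\ve}v_b$, $f_k^{\vp}v_b$ are nonzero. Then the vectors $\eta_b=\T_0v_b$ satisfy \eqref{normal}.
\end{pro}

\begin{proof}
A superscript $\fl$ refers to \eqref{eq2} with $\Omega$ replaced by $\Omega_\fl$. We first show that
\begin{equation}\label{levi}
s_k^+(u(t))-s_k^{+,\fl}(u(t))\to0\qquad(t\to0+).
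\end{equation}
For $t\in[0,1]$ put $Q_\gtrless=F_\gtrless(F^\fl_\gtrless)^{-1}$. Let $P_t,P_t^\fl$ be the propagators of the two equations along the real axis, and let $Y^{[t]}$ be given by \eqref{Y} with the roots $\pm\alpha_k$ omitted. Then
\[Q_\gtrless(z)=\lim_{z'\to\pm\infty}P_t(z,z')\,Y^{[t]}(z')\,P_t^\fl(z',z).\]
The $z'$-derivative of this product is $O(z'^{-2})$ uniformly in $t\in[0,1]$. So $Q_\gtrless$ is continuous in $t$ up to $t=0$. The same is true of $M_t=Q_<^{-1}Q_>$, continued through the lower half plane and evaluated at $z=-1$. By definition,
\[S_+=F_<^\fl(-1)^{-1}M_t\,F_<^\fl(-1)\,S_+^\fl.\]
Both $F_<^\fl(-1)$ and $S_+^\fl$ commute with $\chi^{(2)}$. The first is unitary, and the second is bounded in $t$ by (S1) and (S2). At $t=0$ we have $S_+^\fl=q^{\Omega_\fl}$, so by (S3) the part of $M_0$ commuting with $\chi^{(2)}$ is $1$. Hence the part of $S_+-S_+^\fl$ commuting with $\chi^{(2)}$ tends to zero. This gives \eqref{levi}, since $\chi$ has the same eigenvalue on $w_k$ and $w_k'$.

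Now let $t>0$, $\ve=\ve_k(b)$, $\vp=\vp_k(b)$ and $a=(\wt b,\nu_k)$. The $\fl$-equation preserves the span of $v_b\otimes w_k$ and $v_{\te_kb}\otimes w_k'$. So $s_k^{+,\fl}v_b=\sigma v_{\te_kb}$ for a scalar $\sigma$. Suppose $\ve>0$. Up to phases of the basis vectors, $\Omega_\fl$ acts on this plane by
\[\begin{pmatrix}a&d_k\sqrt{\ve(\vp+1)}\\ d_k\sqrt{\ve(\vp+1)}&a+d_k(\ve-\vp-1)\end{pmatrix},\]
with eigenvalues $a+d_k\ve$ and $a-d_k(\vp+1)$. We compute the trace of $S_-^\fl S_+^\fl$ on the plane in two ways, using (S1)--(S3):
\[q^{2a}\big(1+q_k^{2\ve-2\vp-2}\big)+|\sigma|^2=q^{2a}\big(q_k^{2\ve}+q_k^{-2\vp-2}\big).\]
Thus $|\sigma|$ is the modulus of the coefficient in \eqref{normal}. Put $u'=u(t)$ in \eqref{siso}, and let $t\to0$ along a sequence on which $\T(u,u(t))\to\T_0$ and all the phases converge.
\end{proof}

\subsection{The quantum group relations}\label{s:qg}

Define $E_k\in{\rm End}(V)$ by
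\[(q_k-q_k^{-1})E_k=\langle w_k'|\,q^{-\Omega_\h/2}S_+(u)\,q^{-\Omega_\h/2}\,|w_k\rangle.\]
On each weight space it is a positive multiple of $s_k^+(u)$. With $[m]_k=\frac{q_k^m-q_k^{-m}}{q_k-q_k^{-1}}$, Proposition \ref{wall} becomes
\begin{equation}\label{E}
E_k\eta_b=e^{\I\theta_b}\sqrt{[\ve_k(b)]_k[\vp_k(b)+1]_k}\ \eta_{\te_kb}.
\end{equation}

\begin{lem}\label{YB}
On a triple tensor product, $S_+^{23}S_+^{13}S_+^{12}=S_+^{12}S_+^{13}S_+^{23}$.
\end{lem}

\begin{proof}
Consider the integrable system
\[dF=\Big(\I\sum_ap^{(a)}dz_a+\hbar\sum_{a<b}\Omega^{ab}\,d\log(z_b-z_a)\Big)F.\]
Fix an ordering $\sigma$ of the real points $z_1,z_2,z_3$, and let $\delta$ be the smaller of the two gaps. Repeat the proof of Proposition \ref{iso} with $Y=1+\sum_{a<b}Y_1^{ab}/(z_b-z_a)$. The error is now $O(\delta^{-2})$ in every direction. Integrating it in the direction which increases both gaps equally, we get a unitary solution
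\[F_\sigma=\big(1+O(\delta^{-1})\big)\,e^{\I\sum z_ap^{(a)}}\prod_{a<b}|z_b-z_a|^{\hbar\Omega_\h^{ab}}.\]
Let $z_a<z_b$ be adjacent in $\sigma$, let $\sigma'$ exchange them, and let $z_c$ be the third point. Multiply $F_\sigma$ and $F_{\sigma'}$ on the left by the inverse of $e^{\I z_cp^{(c)}}|z_c|^{\hbar(\Omega_\h^{ac}+\Omega_\h^{bc})}$. This factor is unitary and commutes with the two-point system in $(z_a,z_b)$. So the products solve the two-point system up to a coefficient $O(z_c^{-1})$, locally uniformly in complex $z_a\neq z_b$. Along a sequence $|z_c|\to\infty$ they converge to solutions of it. By their asymptotics, the limits are $e^{\I z_a(p^{(a)}+p^{(b)})}F_\gtrless^{ab}(z_b-z_a)$. Hence the clockwise exchange of $z_a,z_b$ continues $F_\sigma$ to $F_{\sigma'}S_+^{ab}$. The braid relation gives the lemma.
\end{proof}

\begin{pro}\label{qgroup}
The operators $E_k,E_k^*$ and the weight grading make $V$ the irreducible $U_q(\g)$-module of highest weight $\lambda$.
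\end{pro}

\begin{proof}
By \eqref{E}, $[E_k,E_k^*]$ acts on $V_\mu$ by $[\mu(\alpha_k^\vee)]_k$. Let $j\ne k$. Apply Lemma \ref{YB} to $W_j\otimes V\otimes W_k$, and take the matrix coefficient from $w_j'\otimes w_k$ to $w_j\otimes w_k'$ in the outer factors. Since $\alpha_j\neq\alpha_k$, Proposition \ref{iso} shows that only the term $q^{\Omega_\h^{13}}$ of $S_+^{13}$ contributes. Also $S_+^{12}=S_-^{21}=(S_+^{21})^*$, by the substitution $z\mapsto-z$ and (S1). So on $V_\mu$ the identity has the form $q^mE_kE_j^*=q^{m'}E_j^*E_k$. With $\nu=\nu_j-\alpha_j$, the factors $12$, $13$, $23$ contribute
\[-(\nu,\alpha_k)-\tfrac12(\alpha_j,\alpha_k),\qquad(\alpha_j,\nu_k)+(\nu,\alpha_k),\qquad-(\alpha_j,\nu_k)+\tfrac12(\alpha_j,\alpha_k)\]
to $m-m'$. The sum is zero, so $[E_k,E_j^*]=0$.

The Serre relations follow as usual. For the adjoint action of the $j$-th $U_{q_j}(\mathfrak{sl}_2)$ on the finite dimensional space ${\rm End}(V)$, the operator $E_k$ is a lowest weight vector of weight $\alpha_k(\alpha_j^\vee)$. It is therefore killed by $(\ad E_j)^{1-\alpha_k(\alpha_j^\vee)}$. Taking adjoints gives the other half. Finally, $q>1$ and $V$ has the character of $L(\lambda)$, which determines the module.
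\end{proof}

\section{An adiabatic theorem on the De Concini-Procesi space}\label{s:adiabatic}

Section \ref{s:shift} collects known facts about $\A(u)$. Section \ref{s:key} proves an identity for its derivatives in $u$, and Section \ref{s:boundary} extends the identity to the boundary. Section \ref{s:transport} deduces the adiabatic theorem. The center of $\gl_n$ plays no role here, so we take $\g$ simple.

\subsection{Shift of argument subalgebras and their eigenlines}\label{s:shift}

Let $\mathbb V_\kappa$ be the vacuum module of level $\kappa$ of the affine Lie algebra. We identify it with $U(t^{-1}\g[t^{-1}])$ and write $x[m]=xt^m$. At the critical level $\kappa_c$, the form $\kappa_c(\,,)$ is $-\frac12$ times the Killing form. Equivalently,
\begin{equation}\label{crit}
\tfrac12\sum_{\alpha\in\Pi}\alpha(y)[x_\alpha,x_{-\alpha}]=-\kappa_c\,y\qquad(y\in\h).
\end{equation}
The Feigin-Frenkel center $\mathfrak z\subset\mathbb V_{\kappa_c}$ consists of the vectors killed by $\g[t]$. For $z\ne0$ and $u\in\g$, apply to $S\in\mathfrak z$ the homomorphism
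\begin{equation}\label{eval}
x[-m]\mapsto(-z)^{-m}x+\delta_{m1}(u,x).
\end{equation}
The result is a polynomial map $u\mapsto I(u)\in U(\g)$, which we call a \emph{universal Hamiltonian}. These maps form a commutative algebra, independent of $z$, and $\A(u)$ is the algebra of their values at $u$. We use the following results.

\begin{itemize}
\item[(A1)] \cite{R1,FFT} The algebra $\A(u)$ commutes with the centralizer of $u$ in $\g$. For $u\in\h_{\rm reg}$ it depends only on the line $\C u$, and contains $\h$ and all $H_y(u)$. There are finitely many universal Hamiltonians whose symbols freely generate ${\rm gr}\,\A(u)$ at every $u\in\h_{\rm reg}$. Thus each PBW filtered piece $\A_{\le N}$ is a vector bundle on $\h_{\rm reg}$ with a frame of universal Hamiltonians.

\item[(A2)] \cite{DP} Let $\widetilde\h\to\h$ be the minimal De Concini-Procesi model of the root arrangement. It is smooth, proper over $\h$, and an isomorphism over $\h_{\rm reg}$. Its boundary divisors $\mathcal D_\fl$ are indexed by the Levi subalgebras $\fl\supset\h$ with $\fl'=[\fl,\fl]$ simple. Near a point lying only on $\mathcal D_\fl$ there are coordinates $(\chi,t,\chi')$ with
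\[u=\chi+t\chi',\qquad\mathcal D_\fl=\{t=0\}.\]
Here $\chi$ has centralizer $\fl$, and $\chi'\in\h\cap\fl'$ is regular in $\fl'$ and takes the value $1$ on a fixed root. The closure $\overline\U$ of $\U$ in $\widetilde\h(\R)$ is a contractible manifold with corners.

\item[(A3)] \cite{HKRW} The bundles $\A_{\le N}$ extend to algebraic subbundles of $U(\g)_{\le N}$ over $\widetilde\h$. The resulting algebra at $(\chi,0,\chi')$ is generated by $\A(\chi)$ and the shift of argument subalgebra $\A_{\fl'}(\chi')\subset U(\fl')$.

\item[(A4)] \cite{FFRy,HKRW} At every point of $\widetilde\h(\R)$, the algebra acts on every finite dimensional irreducible module with simple spectrum and orthogonal eigenlines.
\end{itemize}

We may therefore choose the $\xi_b$ smooth on $\overline\U$. Let $\chi$ be a point of the $k$-th wall, as in Section \ref{s:wall}. By (A1) and (A3), $e_k$ and $f_k$ send each eigenline at $\chi$ to an eigenline or to zero. The crystal operators of \cite{HKRW} are defined by
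\begin{equation}\label{crystal}
\C\,e_k\xi_b(\chi)=\C\,\xi_{\te_kb}(\chi),\qquad\C\,f_k\xi_b(\chi)=\C\,\xi_{\tf_kb}(\chi).
\end{equation}

\subsection{An identity from the first order deformation of the level}\label{s:key}

\begin{pro}\label{key}
For any universal Hamiltonians $I,J$, there is a polynomial map $\Gamma(I,J):\h\to U(\g)^\h$ such that
\[[H_y,\Gamma(I,J)]=[I,\partial_yJ]\qquad\text{on }\h_{\rm reg},\ \text{ for all }y\in\h.\]
\end{pro}

The proof inserts two elements of $\mathfrak z$ at two points of the line, as in the construction of Gaudin Hamiltonians in \cite{FFRe}, and then differentiates in the level.

\begin{proof}
Fix distinct nonzero $z_1,z_2$. Let $I$ and $J$ come from $S,S'\in\mathfrak z$ by \eqref{eval}, with $z=z_1$ and $z=z_2$ respectively. Rational $\g$-valued functions of $t$ with poles in $\{z_1,z_2,\infty\}$ act on $\mathbb V_\kappa\otimes\mathbb V_\kappa$ through their Laurent expansions at $z_1,z_2$, with the cocycle $\kappa({\rm Res}_{z_1}+{\rm Res}_{z_2})(df,g)$. Let $\mathfrak a$ be the Lie algebra of those functions which vanish at infinity, and write $f=f_1t^{-1}+f_2t^{-2}+\cdots$ there. The cocycle vanishes on $\mathfrak a\oplus\g$.

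The map $U(\mathfrak a)\to\mathbb V_\kappa\otimes\mathbb V_\kappa$, $a\mapsto a(1\otimes1)$, respects the PBW filtrations. Its associated graded map is an isomorphism independent of $\kappa$. So it is bijective, and the preimage of any vector is polynomial in $\kappa$. For $u\in\g$, the formula $\ev(f)=f(0)+(u,f_1)$ defines a homomorphism $U(\mathfrak a)\to U(\g)$. On $x(t-z)^{-m}$ it agrees with \eqref{eval}. For $v=a(1\otimes1)$ put $\G_\kappa(v)=\ev(a)$, a polynomial function of $u\in\g$. Checking on generators gives
\begin{equation}\label{equiv}
\G_\kappa(x\cdot v)=[x,\G_\kappa(v)]+\partial_{[u,x]}\G_\kappa(v)\qquad(x\in\g).
\end{equation}

\emph{Step 1.} Write $G=\G_\kappa(v)$ and $\partial_\alpha=\partial_{x_\alpha}$. We claim that for $y,u\in\h$,
\begin{equation}\label{ward}
\G_\kappa(yt\cdot v)=\kappa\,\partial_yG-\sum_{\alpha\in\Pi}\alpha(y)(\partial_{-\alpha}G)\,x_\alpha+\frac12\sum_{\alpha\in\Pi}\alpha(y)\alpha(u)\,\partial_\alpha\partial_{-\alpha}G.
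\end{equation}
Both sides vanish for $v=1\otimes1$. For $f\in\mathfrak a$, the commutator of the operators $yt$ and $f$ is $g+x+\kappa(y,f_1)$, where $x=[y,f_1]\in\g$ and $g=[y,tf-f_1]\in\mathfrak a$. Since $[u,y]=0$, we have $\ev(g)=-x$. By \eqref{equiv},
\[\G_\kappa(yt\cdot fv)=\ev(f)\,\G_\kappa(yt\cdot v)+\kappa(y,f_1)G-Gx+\partial_{[u,x]}G.\]
The right side of \eqref{ward} obeys the same recursion when $G$ is replaced by $\ev(f)G$. This follows from the Leibniz rule and $x=\sum_\alpha\alpha(y)(x_{-\alpha},f_1)x_\alpha$. The claim follows by induction.

\emph{Step 2.} Let $v$ be $\g$-invariant, so that \eqref{equiv} vanishes for all $u\in\g$. Use it for $x=x_{-\alpha}$, and use its derivative $\partial_{-\alpha}$ for $x=x_\alpha$. At $u\in\h$ this gives
\[\alpha(u)\,\partial_{-\alpha}G=[x_{-\alpha},G],\qquad\alpha(u)\,\partial_\alpha\partial_{-\alpha}G=\partial_{[x_\alpha,x_{-\alpha}]}G-[x_\alpha,\partial_{-\alpha}G].\]
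By the first identity, $[H_y,G]=\frac12\sum_\alpha\alpha(y)\big(x_\alpha\,\partial_{-\alpha}G+(\partial_{-\alpha}G)x_\alpha\big)$. Substituting the second in \eqref{ward} and using \eqref{crit}, we get
\begin{equation}\label{ward2}
\G_\kappa(yt\cdot v)=\epsilon\,\partial_yG-[H_y,G],\qquad\epsilon=\kappa-\kappa_c.
\end{equation}

\emph{Step 3.} Take $v=S\otimes S'$, which is $\g$-invariant at every level. Let $\delta_y$ be the derivation $x[-m]\mapsto\delta_{m1}(y,x)$. Under \eqref{eval} it becomes $\partial_y$. The operator $y[1]-\kappa\delta_y$ on $\mathbb V_\kappa$ does not depend on $\kappa$, so $y[1]S=\epsilon\,\delta_yS$, and likewise for $S'$. Therefore
\[yt\cdot v=\epsilon\,(\delta_yS\otimes S'+S\otimes\delta_yS').\]
At the critical level, functions regular at $z_2$ kill $S'$, and functions regular at $z_1$ kill $S$. Hence
\[\G_{\kappa_c}(S\otimes S')=IJ,\qquad\G_{\kappa_c}(\delta_yS\otimes S')=(\partial_yI)J,\qquad\G_{\kappa_c}(S\otimes\delta_yS')=(\partial_yJ)I.\]
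Define $\Gamma(I,J)$ by $\G_\kappa(v)=IJ+\epsilon\,\Gamma(I,J)+O(\epsilon^2)$. For $u\in\h$ it commutes with $\h$, by \eqref{equiv}. The coefficient of $\epsilon$ in \eqref{ward2} is
\[(\partial_yI)J+(\partial_yJ)I=\partial_y(IJ)-[H_y,\Gamma(I,J)],\]
which is the assertion.
\end{proof}

\subsection{Regularity at the boundary}\label{s:boundary}

Let $H_y^\fl$ denote the part of the sum $H_y$ over the roots of $\fl$. By very general we mean outside a countable union of algebraic hypersurfaces. The next lemma is a variant of Rybnikov's centralizer theorem \cite{R2}, which covers $\fl=\g$.

\begin{lem}\label{central}
Let $\chi'\in\h\cap\fl'$ be very general. If $Z\in U(\g)^\h$ commutes with all $H_y^\fl(\chi')$, then it commutes with $\A_{\fl'}(\chi')$.
\end{lem}

\begin{proof}
Consider the weight space of weight $\mu-\beta$ in the Verma module $M_\fl(\mu)$, with its PBW basis $\prod_\alpha x_{-\alpha}^{n_\alpha}v_\mu$. Up to a scalar, $K_\alpha$ acts as $x_{-\alpha}x_\alpha$, whose matrix is affine in $\mu$. Its linear part in $\mu$ preserves the filtration by $\sum n_\alpha$, and acts on the associated graded space diagonally, by $n_\alpha(\mu,\alpha)$. So, up to a common scalar, the linear part of $H_y^\fl(\chi')$ has the eigenvalues
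\[\sum_\alpha n_\alpha(\mu,\alpha)\,\alpha(y)/\alpha(\chi').\]
These are distinct functions of $(\mu,y,\chi')$, because the functions $1/\alpha(\chi')$ are linearly independent. Thus the discriminant of $H_y^\fl(\chi')$ is not identically zero. For very general $(\mu,y,\chi')$, it follows that $H_y^\fl(\chi')$ has simple spectrum on every weight space of every $M_\fl(\mu-\gamma)$, with $\gamma$ in the root lattice of $\g$.

For very general $\mu$, the Casimir element of $\fl$ also separates the modules $M_\fl(\mu-\gamma)$. Hence the Verma module of $\g$ splits under $\fl$ as $M_\g(\mu)=\bigoplus_\gamma M_\fl(\mu-\gamma)\otimes N_\gamma$. This Casimir element is $2H^\fl_{\chi'}(\chi')$ plus an element of $U(\h)$. So the joint eigenspaces of $\h$ and the $H_y^\fl(\chi')$ in $M_\g(\mu)$ are the spaces $\ell\otimes N_\gamma$, with $\ell$ an eigenline in $M_\fl(\mu-\gamma)$. The element $Z$ preserves them, and each $J\in\A_{\fl'}(\chi')$ is scalar on them. So $[Z,J]$ kills $M_\g(\mu)$ for a Zariski dense set of $\mu$, and is therefore zero.
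\end{proof}

\begin{lem}\label{regular}
Let $I$ be a regular section of $\A_{\le N}$ on a Zariski open set $O\subset\widetilde\h$. There is a regular map $R$ from $O$ to a finite dimensional subspace of $U(\g)^\h$ such that, on $O\cap\h_{\rm reg}$,
\begin{equation}\label{R}
[H,R]=[I,[I,dI]].
\end{equation}
\end{lem}

\begin{proof}
On $O\cap\h_{\rm reg}$ write $I=\sum g_jI_j$, with regular functions $g_j$ and universal Hamiltonians $I_j$. Put $\Gamma=\sum g_jg_l\,\Gamma(I_j,I_l)$. By Proposition \ref{key}, $[H,\Gamma]=[I,dI]$. So $R=[I,\Gamma]$ satisfies \eqref{R}. Since $O$ is smooth, it remains to show that $R$ has no pole along a boundary divisor meeting $O$.

Let $J$ be a universal Hamiltonian. Differentiating $[I,J]=0$ gives $[I,dJ]=[J,dI]$. Therefore $\ad_J^2\Gamma-\ad_I^2\Gamma(J,J)$ commutes with $H$. By Lemma \ref{central} for $\fl=\g$, it commutes with $I$ at very general $u$, hence at all $u$. That is,
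\begin{equation}\label{cocycle}
\ad_J^2R=\ad_I^3\,\Gamma(J,J).
\end{equation}
The right side is regular on $O$.

Suppose that $R$ has a pole of order $m>0$ along $\mathcal D_\fl\cap O$. Choose a real point $(\chi,0,\chi')\in O$, with $\chi'$ as in Lemma \ref{central}, at which $Z=(t^mR)|_{t=0}$ is defined and nonzero. For $y\in\h\cap\fl'$, the vector field $t\partial_y$ is regular at this point, and $tH_y\to H_y^\fl(\chi')$. So \eqref{R} gives $[H_y^\fl(\chi'),Z]=0$, and $Z$ commutes with $\A_{\fl'}(\chi')$. By \eqref{cocycle}, $\ad_{J(\chi)}^2Z=0$ for every $J$.

Take any finite dimensional irreducible module. On it $J(\chi)$ is diagonalizable, so it commutes with $Z$. By (A3) and (A4), $Z$ is diagonal in the eigenbasis at $(\chi,0,\chi')$. On the other hand, $R=[I,\Gamma]$ has zero diagonal in the eigenbasis at $(\chi,t,\chi')$ for small real $t\neq0$, and this basis is continuous in $t$. So $Z$ acts by zero. As the module was arbitrary, $Z=0$, a contradiction.
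\end{proof}

Define real $1$-forms $\E_b$ on $\U$ and smooth $1$-forms $\Theta_{ab}$ on $\overline\U$ by
\[H\xi_b=\E_b\,\xi_b,\qquad d\xi_b=\sum_a\Theta_{ab}\,\xi_a.\]

\begin{pro}\label{divide}
For $a\ne b$ there is a smooth function $X_{ab}$ on $\overline\U$ such that $\Theta_{ab}=(\E_a-\E_b)X_{ab}$ on $\U$. It is zero if $\wt a\ne\wt b$.
\end{pro}

\begin{proof}
Near a given point of $\overline\U$, by (A3) and (A4), there is a regular section $I$ with distinct eigenvalues $I_b$ on $V$. Differentiating $I\xi_b=I_b\xi_b$ gives $(dI)_{ab}=(I_b-I_a)\Theta_{ab}$. So the $(a,b)$ entry of \eqref{R} reads $(\E_a-\E_b)R_{ab}=(I_b-I_a)^3\Theta_{ab}$. Take $X_{ab}=R_{ab}/(I_b-I_a)^3$ locally, and patch by a partition of unity.
\end{proof}

\subsection{The WKB approximation of the Casimir transport}\label{s:transport}

\begin{thm}\label{adiabatic}
For all $u,u'\in\U$ and $b\in B$, we have $\T(u,u')\,\xi_b(u')\approx\xi_b(u)$, with a constant independent of both $u$ and $u'$.
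\end{thm}

\begin{proof}
A dilation of $u$ preserves the eigenlines. Its transport is scalar on each weight space, because $\sum_{\alpha>0}K_\alpha$ is. So we may assume $|u|=|u'|=1$. Fix a Riemannian metric on $\widetilde\h(\R)$. By (A2), any two such points are joined by a path in $\U$ of bounded length, inside a fixed compact subset of $\overline\U$.

Let $\E={\rm diag}(\E_b)$, let $\Theta^0$ be the diagonal part of $\Theta$, and put $X_{bb}=0$. The matrix $C(u,u')$ of $\T(u,u')$ in the eigenbases is the propagator of $dC=(\hbar\E-\Theta)C$. Let $C^0$ be the propagator of $dC^0=(\hbar\E-\Theta^0)C^0$ along the path. Both are unitary, and $C^0$ is diagonal. Put $L=1+X/\hbar$. Since $\Theta-\Theta^0=[\E,X]$,
\[dL-(\hbar\E-\Theta)L+L(\hbar\E-\Theta^0)=\hbar^{-1}\Xi,\qquad\Xi=dX+\Theta X-X\Theta^0.\]
Integrating along the path, we get
\begin{equation}\label{duhamel}
C(u,u')L(u')=L(u)\,C^0(u,u')-\frac1\hbar\int_{u'}^uC(u,\cdot)\,\Xi\,C^0(\cdot,u').
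\end{equation}
Both $X$ and $\Xi$ are smooth on $\overline\U$ and independent of $h$. Hence $C-C^0=O(h^{-1})$ uniformly.
\end{proof}

\section{Crystals and canonical basis in the WKB approximation}\label{s:proofs}

We now prove the four theorems of the introduction, in the order in which they were stated.

\subsection{The proof of Theorem \ref{A}}

By \eqref{crystal}, Proposition \ref{wall} applies to $v_b=\xi_b(\chi)$. So $\eta_b=\T_0\xi_b(\chi)$ satisfies \eqref{normal}. Put $u'=u(t)$ in Theorem \ref{adiabatic} and let $t\to0$ along the sequence defining $\T_0$. This gives $\eta_b\approx\xi_b(u)$. \qed

\subsection{The proof of Theorem \ref{B}}

Fix $k$, $u$ and $b$, and put $\mu=\wt b$. Let $P_m=P_m(h)$ be the orthogonal projection of $V_\mu$ onto the span of the $\eta_a\in V_\mu$ with $\ve_k(a)\ge m$. By \eqref{normal}, its kernel is that of $(s_k^+)^m$ on $V_\mu$. Since $\vp_k-\ve_k$ is constant on a weight, $(s_k^+)^{\ve_k(b)+1}$ and $(s_k^-)^{\vp_k(b)+1}$ have the same kernel on $V_\mu$.

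\begin{lem}\label{leading}
Let $v=v(h)\in V_\mu$ satisfy $v\approx\xi_b(u)$ and $(s_k^+)^{\ve_k(b)+1}v=0$. Then
\[q^{-c_k(b)}s_k^+v\approx\xi_{\te_kb}(u),\qquad q^{-c_k(b)}s_k^-v\approx\xi_{\tf_kb}(u).\]
\end{lem}

\begin{proof}
Note that $c_k(\tf_ka)=c_k(a)$ when $\tf_ka\neq0$. By \eqref{normal} and its adjoint, the claim holds for $v=\eta_b$, and the operators $q^{-c_k(b)}s_k^\pm$ have norm at most $1$ on $\ker P_{\ve_k(b)+1}$. For a suitable $\theta$, the vector $v-e^{\I\theta}\eta_b$ lies in this kernel and has norm $O(h^{-1})$.
\end{proof}

The next lemma rules out exponentially small components along the longer strings.

\begin{lem}\label{carlson}
Let $v\in V_\mu$ be independent of $h$. If $\|P_m(h)v\|=O(e^{-\delta h})$ as $h\to+\infty$ for some $\delta>0$, then $P_m(h)v=0$ for all $h>0$.
\end{lem}

\begin{proof}
Let $r$ be the rank of $P_m$; we may assume $r\ge1$. Let $\omega_0\in\bigwedge^rV_\mu$ be the wedge product of the $\xi_a(\chi)\in V_\mu$ with $\ve_k(a)\ge m$. Along the segment $u(t)$, $0<t\le1$, the Casimir equation on $\bigwedge^rV_\mu$ has the form $\psi'=\hbar(K/t+M(t))\psi$. Here $K$ is induced by $K_{\alpha_k}$, and $M$ is Hermitian and continuous on $[0,1]$. The eigenvalue of $K_{\alpha_k}$ on $\xi_a(\chi)$ is $\frac{d_k}2(2\ve\vp+\ve+\vp)$, with $\ve=\ve_k(a)$ and $\vp=\vp_k(a)$. On $V_\mu$ it increases with $\ve$. So $\omega_0$ belongs to the largest eigenvalue $\varkappa$ of $K$.

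Let $\hbar$ now range over the half plane ${\rm Re}\,\hbar\ge0$, and consider
\[\omega(t)=\omega_0+\hbar\int_0^t(s/t)^{\hbar(\varkappa-K)}M(s)\,\omega(s)\,ds.\]
The matrix power has norm at most $1$. So the Neumann series converges, and $\|\omega(1)\|\le e^{c|\hbar|}$ for some $c$. The vector $\omega(1)$ is continuous in $\hbar$, and holomorphic for ${\rm Re}\,\hbar>0$. The function $t^{\hbar\varkappa}\omega(t)$ solves the Casimir equation, and $\omega(t)\to\omega_0$ as $t\to0$. Hence $\omega(1)$ is a unit vector for imaginary $\hbar$. For $\hbar=\I h/2\pi$ it equals $(\bigwedge^r\T_0)\omega_0$ up to a phase, so its contraction with $\langle v,\cdot\rangle$ has norm $\|P_m(h)v\|$.

Let $g(\hbar)$ be a coordinate of this contraction. The function $g(\hbar)\overline{g(\bar\hbar)}$ is of exponential type in the half plane, and decays exponentially along both halves of the imaginary axis. By Carlson's theorem \cite[\S5.8]{Ti}, such a function is identically zero. So $g=0$.
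\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Lemma \ref{leading} gives (b)$\Rightarrow$(c), and (c)$\Rightarrow$(a) is clear. Assume (a). Let $m$ be the largest integer for which $P_m(h)\xi_b(u)$ is not identically zero in $h$. Then $m\ge\ve_k(b)$ by Theorem \ref{A}, and $m\ge1$ by (a). Put
\[r(h)=q^{-(\mu,\nu_k)-d_km}\,\|s_k^+\xi_b(u)\|.\]
By \eqref{normal}, for large $h$,
\[\tfrac12\|P_m\xi_b(u)\|\le r(h)\le\|P_m\xi_b(u)\|+q^{-1}.\]
Suppose $m>\ve_k(b)$. Then $P_m\eta_b=0$, so $r(h)=O(h^{-1})$. By (a), $r(h)$ is asymptotic to a nonzero multiple of $e^{c'h}$ for some $c'$, and so $c'<0$. Thus $P_m\xi_b(u)$ is exponentially small, and Lemma \ref{carlson} contradicts the choice of $m$. Hence $m=\ve_k(b)\ge1$, which is (b). For $s_k^-$, use the adjoint of \eqref{normal} and index the same projections by $\vp_k$.
\end{proof}

\subsection{The proof of Theorem \ref{C}}

Normalize the canonical basis so that its highest vector has norm one. Let $D$ act on $V_\mu$ by $q^{((\mu,\mu)-(\lambda,\lambda))/4}$. Then $\langle D\,\cdot,D\,\cdot\rangle$ is Kashiwara's polarization, his parameter being our $q^{-1}$. Let $\mathbf f_k$ be the Kashiwara operator, defined on divided powers by $\mathbf f_k(E_k^*)^{(m)}v=(E_k^*)^{(m+1)}v$ for $E_kv=0$. We use three facts from \cite{Ka}.
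\begin{itemize}
\item[(K1)] $\langle DG_a,DG_b\rangle=\delta_{ab}+O(q^{-1})$.
\item[(K2)] $\mathbf f_kG_b=G_{\tf_kb}+\sum_aO(q^{-1})\,G_a$.
\item[(K3)] $(E_k^*)^mV$ is spanned by the $G_a$ with $\ve_k(a)\ge m$.
\end{itemize}
The error terms are rational functions of $q$ which do not depend on $u$.

If $\tf_ka\neq0$, then \eqref{E} shows that $\mathbf f_k\eta_a$ is a multiple of $\eta_{\tf_ka}$, with a coefficient of modulus
\[\sqrt{[\vp_k(a)]_k/[\ve_k(a)+1]_k}=q_k^{(\vp_k(a)-\ve_k(a)-1)/2}\big(1+O(q^{-2})\big).\]
Otherwise $\mathbf f_k\eta_a=0$. Conjugation by $D$ cancels the power of $q_k$. So $D\mathbf f_kD^{-1}$ is uniformly bounded, and Theorem \ref{A} gives
\[D\mathbf f_kD^{-1}\xi_a(u)\approx\xi_{\tf_ka}(u).\]
By (K1) and (K2), the same operator sends $DG_a$ to $DG_{\tf_ka}+O(q^{-1})$. Every $b$ is obtained from the highest element by operators $\tf_k$, so induction gives $DG_b\approx\xi_b(u)$. As $\{\xi_b(u)\}$ is orthonormal, for large $h$ the dual basis $\{D^{-1}G_b^*\}$ is also within $O(h^{-1})$ of it, up to phases. Since $D$ is scalar on weight spaces, normalizing gives $G_b/\|G_b\|\approx\xi_b(u)$ and $\zeta_b\approx\xi_b(u)$. (For bounded $h$ these estimates between unit vectors are trivial.)

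By (K3), $\zeta_b$ is orthogonal to $(E_k^*)^{\ve_k(b)+1}V$. So it is killed by $E_k^{\ve_k(b)+1}$, hence by $(s_k^+)^{\ve_k(b)+1}$. Lemma \ref{leading} completes the proof. \qed

\begin{rmk}\label{convention}
Conjecture 1.24 of \cite{X1} applies the canonical basis of the positive part of $U_q(\gl_n)$ to the lowest vector, using the generators $(S_+)_{kk}^{-1}(S_+)_{k,k+1}/(q^{-1}-q)$. These generators equal $-DE_kD^{-1}$, so they produce the same lines as the $E_k$. The canonical bases built from the lowest and from the highest vector agree up to a common scalar \cite[Proposition 21.1.2]{Lu}. Thus the nonzero vectors in that conjecture are multiples of the $G_b$.
\end{rmk}

\subsection{The proof of Theorem \ref{D}}

Take $\chi={\rm diag}(u_1,u_1,u_3)$ and use $\tau$ as the coordinate on the segment from $\chi$ to $u$. On this segment
\[H=(K_{\alpha_1}+sK_{\alpha_2})\frac{d\tau}\tau,\qquad s=\frac{\tau}{\tau-1}.\]
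Let $v_0,\dots,v_r$ be the orthonormal Gelfand-Tsetlin basis of the given weight space, where the pattern of $v_l$ has middle row $(m_1-l,m_2+l)$. Up to phases $v_l=\xi_{b_l}(\chi)$, with $\ve_1(b_l)=\ve_1(b_0)-l$. Below we abbreviate the index $b_l$ to $l$, and let $b=b_m$, $m\geq1$.

The matrix $K_{\alpha_1}$ is diagonal. With $N=m_1-m_2+1\ge2r+1$, its entries $a_l$ satisfy
\[a_l-a_j=(j-l)(N-l-j).\]
On the weight space, $K_{\alpha_2}$ is $e_{23}e_{32}$ plus a scalar. By the Gelfand-Tsetlin formulas \cite{Mo} it is real and tridiagonal. Its off-diagonal entries $\beta_l=\langle e_{32}v_{l-1},e_{32}v_l\rangle$ are nonzero, because these two vectors share exactly one pattern, with middle row $(m_1-l,m_2+l-1)$. It follows that $(1-\tau)K_{\alpha_1}-\tau K_{\alpha_2}$ has simple spectrum for $0\le\tau\le1$. Its eigenvectors are the $\xi_l$, which we take real and analytic on $[0,1]$. The forms $\E_l-\E_j$, $l\neq j$, have no zero on $(0,1)$ and have a pole at $0$. So $X$ vanishes at $\tau=0$ on this weight space.

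\emph{Step 1: $X_{m0}$ has finitely many zeros.} By perturbation theory at $s=0$, for $j\le m$ the $v_j$-coordinates of $\xi_0$ and $\xi_m$ have the leading terms
\[s^j\prod_{l=1}^j\frac{\beta_l}{a_0-a_l}\qquad\text{and}\qquad s^{m-j}\prod_{l=j}^{m-1}\frac{\beta_{l+1}}{a_m-a_l}.\]
For $j>m$ they are $O(s^j)$ and $O(s^{j-m})$. Let $\gamma_js^m$ be the product of the two displayed terms. Then
\[\langle\xi_m,s\partial_s\xi_0\rangle=s^m\sum_{j=0}^mj\gamma_j+O(s^{m+1}),\qquad\frac{\gamma_{j+1}}{\gamma_j}=\frac{(j-m)(j+m-N)}{(j+1)(j+1-N)}.\]
By the Chu-Vandermonde identity,
\[\sum_jj\gamma_j=\gamma_0\,\frac{m(N-m)}{1-N}\,{}_2F_1(1-m,m+1-N;2-N;1)=\gamma_0\,m(N-m)\,\frac{(1-m)_{m-1}}{(1-N)_m}\ne0.\]
So the analytic form $\Theta_{m0}$ is nonzero, and $X_{m0}$ has finitely many zeros on $(0,1)$. If $r=1$ it has none. Indeed, at a zero $\langle\xi_1,K_{\alpha_2}\xi_0\rangle=0$, so $\xi_0$ would be a common eigenvector of $K_{\alpha_1}$ and $K_{\alpha_2}$. This is impossible since $\beta_1\ne0$.

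\emph{Step 2: the first correction.} Apply \eqref{duhamel} on $[\tau',\tau]$. Replacing $C$ by $C^0$ under the integral changes the right side by $O(h^{-2})$. The $(m,0)$ entry of the integral is then oscillatory, with the smooth amplitude $\Xi_{m0}$ and the phase $\hbar\int(\E_0-\E_m)$, which has no stationary point. By the Riemann-Lebesgue lemma it tends to zero. The convergence is uniform in $\tau'$, since the part over $[0,\delta]$ is $O(\delta)$. Let $\tau'\to0$ and use $X(0)=0$. We obtain
\begin{equation}\label{overlap}
|\langle\xi_m(u),\eta_0\rangle|=\frac{\varrho+o(1)}h,\qquad\varrho=2\pi|X_{m0}(\tau)|.
\end{equation}

\emph{Step 3.} Expand $\xi_m(u)$ in the basis $\eta_l$ and apply \eqref{normal}. Since $c_1(b_l)=c_1(b_0)-l$, the terms with $l\ge1$ are $O(q^{c_1(b_0)-1})$. By \eqref{overlap} and $\ve_1(b_0)\geq1$, the term $l=0$ gives the stated asymptotics whenever $X_{m0}(\tau)\neq0$. The factor $h^{-1}$ rules out condition (a) of Theorem \ref{B}, and hence \eqref{ansatz}.

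Finally, $\zeta_b$ and any vector $\eta_b$ as in Theorem \ref{A} are killed by $(s_1^+)^{\ve_1(b)+1}$, so they are orthogonal to $\eta_0$. By \eqref{overlap}, their distance from every $e^{\I\theta}\xi_b(u)$ is at least $(\varrho+o(1))/h$. This proves the optimality of the rate. \qed

\end{document}
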